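# Positive Ricci Curvature on Links: Isolated klt Singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the link of an isolated klt singularity of any dimension admits a Riemannian metric of positive Ricci curvature. No $\mathbb C^*$-action is assumed, and the metric tangent cone may have non-isolated singularities. This answers a question of Kollár. The main step is to construct a vector field that is almost a homothety of a Ricci-flat Kähler metric near the singular point, with control at every scale where curvature concentrates.

## 1 Introduction

All varieties are complex. Let $x\in X$ be an isolated klt singularity of dimension $n\ge2$. If $X$ has a good $\mathbb C^*$-action, its link is a Seifert bundle over a Fano orbifold and carries a Sasakian metric of positive Ricci curvature [BGN03]. Kollár asked whether log terminality is connected with positive Ricci curvature in the absence of such an action [Kol05, Problem 87(3)]. Finiteness of the fundamental group, which would follow by Myers' theorem, has since been proved algebraically [Xu14, Bra21]. Metrics on many highly connected manifolds, including hypersurface links, can be built by surgery [CW17]. In this paper we treat all isolated klt singularities.

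### 1.1 The strategy of curving a link

Near $x$ there is a Ricci-flat Kähler metric. Small links converge to the cross-section of its tangent cone, which is Einstein with positive constant but is usually singular. Near that singular set, the curvature of the link concentrates at many scales. We control this in two steps.

In the first step, we construct a vector field $V$ that approximates the Euler field and satisfies $|\nabla V|\le C\varrho^{\gamma-1}$. Here $\varrho$ is the curvature radius and $\gamma<1$ is arbitrary. Such a field must follow the small bubbles as they move. We obtain their velocities from a derivation of a non-archimedean field, and use Ricci-flatness to show that these velocities are bounded and Hölder continuous. A finiteness principle then converts them into an honest vector field. Related ideas appear in the theory of Lipschitz stratifications [Mos85, HY18].

In the second step, we give the link the quotient metric defined by $V$. Its Ricci curvature is positive away from the bubbles and is $O(\varrho^{\gamma-2})$ everywhere. We remove the negative part by a conformal change, using a weak Harnack inequality that is uniform across the bubbles.

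### 1.2 Geometry of links

**Theorem 1.1.** *The link of an isolated klt singularity of dimension $n\geq2$ admits a Riemannian metric of positive Ricci curvature.*

We prove a more precise statement. Let $\Theta$ be the volume density at $x$ of the Ricci-flat metric of Section 2.1.

**Theorem 1.2.** *For every $\epsilon>0$, the link admits a metric $h$ with $\operatorname{Ric}(h)\ge(2n-2-\epsilon)h$ and $\operatorname{vol}(h)\ge(\Theta-\epsilon)\operatorname{vol}(S^{2n-1})$.*

On limits of Kähler–Einstein Fano manifolds, $n^n\Theta$ is the normalized volume [LX18, Corollary 5.7].

### 1.3 Applications to Gorenstein singularities

Rational Gorenstein singularities are canonical, so we obtain the following.

**Corollary 1.3.** *The link of every isolated rational Gorenstein singularity admits positive Ricci curvature. This applies to $\{uv=f(z)\}$ for every germ $f$ with an isolated critical point.*

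**Remark 1.4.** The converse of Theorem 1.1 is false. For large pairwise coprime $a_j$, the singularity $\sum_{j=1}^4z_j^{a_j}=0$ is not klt, and its link is $S^5$. We make no claim about Einstein metrics.

### 1.4 Outline of the paper

Part I constructs $V$. Section 2 collects the background, which rests on the recent RCD theorem of Guo–Song–Sturm [GSS26] and on Donaldson–Sun theory [DS17]. We use the latter outside its original smoothable setting and explain there why its proofs apply. Section 3 studies holomorphic functions on small balls. Section 4 introduces the derivation, and Section 5 proves the finiteness principle.

Part II concerns the link. Section 6 defines the quotient metric, and Section 7 corrects it.

# Part I. An almost homothetic vector field

## 2 Preliminary and background results

**Notation and Conventions.** Put $m=2n-1$ and fix exponents
$$\beta=1-\frac1{m-1}<\gamma_0<\gamma<1 .$$
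In Part I, a *field* is a smooth $(1,0)$ vector field. We write $\|\cdot\|_B$ for the $L^2$ norm with respect to the normalized volume of a ball $B$.

### 2.1 Ricci-flat metrics and tangent cones

By Artin's algebraization and resolution of singularities, we may assume that $x$ is the only singular point of a projective variety $\bar X$. Let $X\subset\mathbb A^N$ be an affine neighbourhood, with $x=0$.

Choose an ample line bundle $\mathsf L$ and an adapted measure that equals $|\Omega|^{2/q}$ near $x$, where $\Omega$ generates $qK_X$. By [EGZ09], a multiple of this measure is the volume form of a Kähler current $\omega\in 2\pi c_1(\mathsf L)$ with bounded potentials, smooth away from $x$. Its Ricci curvature is bounded. On a Stein neighbourhood $U$ of $x$, it is Ricci-flat and equals $i\partial\bar\partial\varphi_U$ with $\varphi_U$ bounded.

**Theorem 2.1** ([GSS26, Theorems 1.1 and 1.4, Corollary 1.1]). *The metric completion of $(\bar X\setminus\{x\},\omega)$ is a non-collapsed RCD space homeomorphic to $\bar X$. There are $k_0$ and $b>0$ such that, for every multiple $k$ of $k_0$ and every point $y$, some section of $\mathsf L^k$ has $L^2$ norm one for $k\omega$ and length at least $b$ at $y$.*

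**Theorem 2.2** (Donaldson–Sun).

1. *Every pointed limit $Z$ of rescalings of $\omega$ near $x$, by factors tending to infinity, is a normal complex space. Locally, every holomorphic function on $Z$ is a uniform limit of holomorphic functions.*
2. *Let $t_i=2^{-i}$. There are regular functions $z_j$ with an isolated common zero at $x$, weights $d_j>0$, and matrices $A_i$ commuting with $\mathsf E=\operatorname{diag}(d_j)$, such that $\log\|A_i^{\pm1}\|=o(i)$ and the following holds. Along every subsequence for which $(X,t_i^{-2}\omega,x)$ converges to a tangent cone $\mathcal C$, the maps $F_i=A_i(t_i^{-d_j}z_j)_j$ subconverge to an embedding of $\mathcal C$ by homogeneous functions of degrees $d_j$.*

These statements are proved in [DS17, §§2.1 and 3.2] for limits of smooth polarized Kähler–Einstein manifolds. See [Zha24, §3] for a summary of (2). The $z_j$ can be made regular by truncating their Taylor series.

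The proofs are local at the base point. They use the approximating manifolds only through four facts, each of which holds here.

- *Cheeger–Colding theory, with smooth convergence off a set of codimension four.* This follows from Theorem 2.1 and [DPG18], together with [CN15] away from $x$.
- *Sup and gradient estimates for holomorphic sections.* These hold on RCD spaces; compare [Sze24].
- *Hörmander's estimate.* It applies because $\bar X\setminus\{x\}$ has a complete Kähler metric [Dem82].
- *A parallel pluricanonical form.* This is $\Omega$.

The central point in (2) is that all tangent cones at $x$ have the same holomorphic spectrum. They form a connected family on which the spectrum is continuous. Only countably many spectra can occur, because the Reeb vector of a Ricci-flat cone, isolated or not, uniquely minimizes the normalized volume on its Reeb cone [LX18, Theorems 1.3 and 1.5, Proposition 3.10].

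### 2.2 Infinitesimal scales

Fix a nonprincipal ultrafilter on the indices $i$ and pass to ultraproducts. An object is *internal* if it is given by a sequence of ordinary objects, and *standard* if that sequence is constant. A number is *finite* if it is bounded by a standard number. We write $a\approx b$ if $a-b$ is infinitesimal. The letters $C,c$ denote standard positive constants.

We use countable saturation and its consequence, *overspill*:

- An internal function that is finite at every point of an internal set has a finite bound there.
- An internal property that holds for all positive infinitesimals holds for all small standard numbers.
- An internal property that holds for all small standard positive numbers holds for some infinitesimal.

Put $t=(t_i)$ and $w_j=t^{-d_j}z_j$. Let $F=Aw$, and let $g$ be the metric $t^{-2}\omega$.

A number $a$ is *moderate* if $|a|\le t^{-k}$ for some standard $k$. It is *negligible* if $|a|\le t^k$ for all standard $k$. It is *polynomially small* if $|a|\le t^\delta$ for some standard $\delta>0$. We write $a\lesssim b$ if $a\le t^{-\epsilon}b$ for all standard $\epsilon>0$. Thus $\|A^{\pm1}\|\lesssim1$.

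Unless stated otherwise, points lie in an annulus $R^{-1}\le d(x,\cdot)\le R$, with $R$ standard and large. Radii are at most a small standard $r_0$. We shrink the annulus and the allowed radii finitely many times without comment. All these balls are smooth, Ricci-flat and uniformly non-collapsed. The *blow-up at $(y,r)$* is the ultralimit of $(X,r^{-2}g,y)$.

Let $\varrho(p)$ be the largest $s\le r_0$ such that $|\mathrm{Rm}|\le s^{-2}$ on $B(p,s)$. This function is 1-Lipschitz. At scale $\varrho$ the metric has bounded geometry and good holomorphic coordinates. By [CN15],
$$\operatorname{vol}\big(B(y,r)\cap\{\varrho\le s\}\big)\le C(s/r)^3\operatorname{vol}B(y,r)\qquad(s<r).\tag{2.1}$$

**Lemma 2.3.**

1. *Each $B(y,r)$ lies in a Stein open subset of $B(y,Cr)$ on which $g$ has a Kähler potential bounded by $Cr^2$.*
2. *On the annulus, $t^k\le|p|\le Ct$ for a standard $k$. The metric $g$ and the Euclidean metric agree up to moderate factors, and $1/\varrho$ is moderate.*

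*Proof.* (1) Take the section $s$ of Theorem 2.1 with $k$ comparable to $(Crt)^{-2}$. Its length is uniformly Lipschitz for $k\omega$. The component of $\{|s|>b/2\}$ containing $y$ is Stein and contains a ball of definite radius. Its diameter is bounded, by the $L^2$ bound and non-collapsing. A multiple of $-\log|s|^2$ is the required potential.

(2) Regular functions are Lipschitz for $\omega$, and $|F|\ge c$ on the annulus. This gives the bounds for $|p|$ and a lower bound for $\omega$. By Łojasiewicz's inequality, $\omega^n=c|\Omega|^{2/q}$ is at most a moderate multiple of the Euclidean volume form, which gives the upper bound. The interior curvature estimate of [SW12, Theorem 1.1] is polynomial in the equivalence constant and the inverse radius. Applied to the static flow, it bounds $1/\varrho$. ∎

Fix $\sigma_0=t^k$, with $k$ standard and so large that $\sigma_0/\varrho$ is infinitesimal everywhere.

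### 2.3 Elliptic estimates

Put
$$T_r(V,y)=\sup_{s\le r}s^{1-\gamma}\|\nabla V\|_{B(y,s)},\qquad T=T_{r_0}.$$
Kato's and Poincaré's inequalities give
$$\big\||V|-|V(y)|\big\|_{B(y,r)}\le Cr^\gamma\, T_r(V,y).\tag{2.2}$$
The same holds if the supremum is restricted to radii at least $s$ and $|V(y)|$ is replaced by the average of $|V|$ over $B(y,s)$.

Since $g$ is Kähler and Ricci-flat, every field satisfies $\nabla^*\nabla V=\nabla^*E$ with $|E|\le C|\bar\partial V|$. Hence its harmonic replacement on a ball $B$ of radius $r$ differs from it by at most $Cr\|\bar\partial V\|_B$ in the norm $\|\cdot\|_B$.

**Lemma 2.4.** *Let $V$ be a moderate field on $B(y,r)$, and let $\mu$ be non-negligible. Suppose that $r|\bar\partial V|\le\mu$, and that $|V|\le\mu$ outside a set of polynomially small relative volume. Then $|V|\le C\mu$ on $B(y,r/2)$.*

*Proof.* For standard $\frac12\le a<a'\le1$, Moser iteration gives
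$$\sup_{B(y,ar)}|V|\le C\big(\|V\|_{B(y,a'r)}+\mu\big)\le C\mu+t^\delta\sup_{B(y,a'r)}|V|.$$
Here $\delta>0$ is standard and independent of $a,a'$. Iterate a sufficiently large standard number of times. ∎

The next lemma rests on a Liouville theorem for one-forms that goes back to [CT94]; see also [HS17, Chi19].

**Lemma 2.5.** *Let $V$ be a field and $E=\bar\partial V$, or let $V$ be a function with $\Delta V=\nabla^*E$. For $s\le r/2$,*
$$s^{1-\gamma}\|\nabla V\|_{B(y,s)}\le C\Big(r^{-\gamma}\|V\|_{B(y,r)}+\sup_{s\le s'\le r}s'^{\,1-\gamma}\|E\|_{B(y,s')}\Big).$$
*The same holds for any standard exponent in $(0,1)$ in place of $\gamma$.*

*Proof.* For functions, this is Campanato iteration with harmonic replacement and the Cheng–Yau gradient estimate.

For a field, let $\alpha$ be its dual $(0,1)$-form. Then $|\nabla V|\le C(|d\alpha|+|E|)$. Put
$$\Phi(s)=\inf\{\|\alpha-du\|_{B(y,s)}:u\text{ harmonic}\}.$$
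Since $du$ is harmonic and closed, Caccioppoli's inequality reduces the lemma to a bound on $s^{-\gamma}\Phi(s)$. We claim that, for a small fixed $\theta$,
$$\Phi(\theta s)\le\tfrac12\theta^\gamma\Phi(s)+Cs\|E\|_{B(y,s)}\tag{2.3}$$
whenever $B(y,s)$ is sufficiently close to a ball about the vertex of a cone. By volume monotonicity this covers all but boundedly many of the scales $\theta^jr$. At the other scales we have $\Phi(\theta s)\le C\Phi(s)$. Thus (2.3) implies the lemma.

By harmonic replacement and compactness, it suffices to consider a bounded harmonic $W^{1,2}$ one-form on a ball in a limit cone $C(\Sigma)$. Harmonic functions on the cone are $W^{1,2}$ limits of harmonic functions. By (2.1), the singular set has capacity zero, which justifies the integrations by parts below.

Expand the form in eigensections of the connection Laplacian along $\Sigma$. The terms are mutually orthogonal and have norms homogeneous of degrees $\mu\ge0$. Those with $\mu\ge1$ contribute $O(\theta)$ on the ball of radius $\theta$. It remains to show that a term $\alpha$ with $\mu<1$ is the differential of a harmonic function.

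Test the equation against $d(\chi(r)\phi)$, where $\phi$ is an eigenfunction of $\Sigma$. This shows that the Fourier coefficients of $\operatorname{div}\alpha$ solve the radial Laplace equation. They have degree $\mu-1\in[-1,0)$, so they vanish. Therefore $a=\alpha(r\partial_r)$ is harmonic.

The form $\alpha'=\alpha-da/(1+\mu)$ is harmonic, tangential and divergence free. Since $\operatorname{Ric}_\Sigma=2n-2$, the Bochner–Yano formula gives
$$\mu(\mu+2n-2)\int_\Sigma|\alpha'|^2=\int_\Sigma\big(|\nabla^\Sigma\alpha'|^2+|\alpha'|^2\big)\ge(2n-1)\int_\Sigma|\alpha'|^2 .$$
As $\mu<1$, we get $\alpha'=0$. ∎

We will often apply this to $V\zeta$ with $\zeta$ holomorphic. In that case one may take $|E|\le C|d\zeta|\,|\bar\partial V|$.

**Lemma 2.6.** *For each standard $\delta>0$ there is a standard $\eta>0$ with the following property. Let $r\le\eta r_0$, and let $e_1,\dots,e_k$ be fields, orthonormal at $y$, with $T_{r/\eta}(e_a,y)\le\eta^2r^{-\gamma}$. Then there are holomorphic functions $\zeta_b$ on $B(y,10r)$ such that $|d\zeta_b|\le1+\delta$ and*
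$$|e_a\zeta_b(y)-\delta_{ab}|+\|e_a\zeta_b-\delta_{ab}\|_{B(y,10r)}\le\delta .$$

*Proof.* By overspill we may take $\eta$ infinitesimal. By volume monotonicity, there is a radius $s$ with $r/s\approx0$ and $s\eta/r\approx0$ whose blow-up is a cone with vertex $y$.

By (2.2), the $e_a$ converge in $L^2$ to orthonormal parallel fields on this cone. The Hermitian product of $r\partial_r$ with $e_b$ is holomorphic, and its differential is dual to $e_b$. Lift it to a function $\zeta_b$ by Theorem 2.2(1).

The subharmonic function $(|d\zeta_b|-1)_+$ is infinitesimal in $L^2$, hence pointwise on a smaller ball. The function $e_a\zeta_b-\delta_{ab}$ is also infinitesimal in $L^2$. By Lemma 2.5 and (2.2), it is infinitesimal at $y$ and on every smaller ball about $y$. ∎

## 3 Holomorphic functions on small balls

### 3.1 Charts

Let $c_r(p,q)$ be the supremum of $|f(p)-f(q)|$ over holomorphic functions $f$ on $B(p,r)$ with $|f|\le1$.

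**Lemma 3.1.** *If $d(p,q)\le r/2$, then $c_r(p,q)\le Cc_{2r}(p,q)$. If moreover $d(p,q)\geq r/4$, then $c_r(p,q)\ge c$.*

*Proof.* Rescale so that $r=1$. By overspill, the constants may depend on $p,q,r$. Take a Stein neighbourhood of $B(p,3)$ with bounded potential $\varphi$. By Theorem 2.2(1), near $p$ there is a bounded holomorphic map $G$ with injective limit and $G(p)=0$.

Suppose first that $d(p,q)\approx0$. Let $\chi$ be a cutoff function of $|G|^2$, equal to one on a ball of standard radius. Put
$$\phi=C\varphi+n\chi\big(\log|G|^2+\log|G-G(q)|^2\big).$$
For large $C$, we have $i\partial\bar\partial\phi\ge g$. Also $e^{-\phi}$ is not integrable at $p$ or at $q$.

Given $f$ with $|f|\le1$, solve $\bar\partial u=f\bar\partial\chi$ with weight $\phi$. The holomorphic function $\chi f-u$ agrees with $f$ at $p$ and $q$, and it is bounded by $C$ on $B(p,2)$.

If $d(p,q)\not\approx0$, use separate maps and disjoint cutoffs at the two points. This gives a bounded function with values $1$ at $p$ and $0$ at $q$, which proves both assertions. ∎

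**Proposition 3.2.** *There is a standard $K$ such that each ball $B(y,r)$ has a **chart**, by which we mean a holomorphic map $G$ to a space of standard dimension, with $|G|\le C$, satisfying the following for $p,q\in B(y,r/4)$, $v\in T_pX$ and $s\le r$.*

1. $|G(p)-G(q)|\ge c\,(d(p,q)/r)^K$.
2. $|df(v)|\le C(r/s)^K\sup|f|\cdot|dG(v)|$ *for $f$ holomorphic on $B(p,s)$.*
3. $|v|\le Cs\,(r/s)^K|dG(v)|$ *if $s\le\varrho(p)$.*

*When $r=r_0$, one may take $G=F$.*

*Proof.* It suffices to arrange that $c_r(p,q)\le C|G(p)-G(q)|$. Indeed, Lemma 3.1 gives $c_s\le C(r/s)^Kc_r$, which implies (1) and (2). Applying (2) to holomorphic coordinates gives (3).

Consider the holomorphic functions bounded by one on $B(y,3r)$. Their restrictions to $B(y,2r)$ have an $\epsilon$-net of bounded cardinality, by the gradient estimate. Use its members as the components of $G$. Then
$$c_{4r}(p,q)\le|G(p)-G(q)|+\epsilon c_r(p,q).$$
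For small $\epsilon$, Lemma 3.1 absorbs the last term.

For $F$, only the case $d(p,q)\approx0$ needs proof. The limit of $F$ is an embedding. So a bounded holomorphic function is infinitesimally close, on a ball of standard radius $\sigma$, to a standard holomorphic function of $F$. Hence
$$c_{r_0}(p,q)\le C|F(p)-F(q)|+\epsilon c_\sigma(p,q)$$
with $\epsilon\approx0$. Lemma 3.1 and overspill finish the proof. ∎

### 3.2 Polynomial approximation

**Proposition 3.3.** *Let $r$ be non-negligible and let $f$ be a moderate holomorphic function on $B(y,r)$. For all standard $\epsilon,k>0$, there is a polynomial $P$ of standard degree, with moderate coefficients, such that $|f-P|\le t^k$ on $B(y,t^\epsilon r)$.*

*Proof.* Put $\tau=t^{\epsilon/(K+3)}$ and fix a small standard radius $r_1$. We enlarge the domain of $f$ in steps.

Suppose that $f$ is moderate on $B(y,s)$, and put $s^+=\min(s/\tau,r_1)$. Take a Stein neighbourhood of $B(y,2s^+)$ as in Lemma 2.3. Take a chart $G$ of radius $Cs^+$ covering it, with $G(y)=0$. Then
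$$|G|\ge\tau^{K+1}\ \text{ on }B(y,s)\setminus B(y,s/2),\qquad |G|\le\tau^{K+2}\ \text{ on }B(y,2\tau^{K+3}s).$$

Let $\chi$ be a cutoff supported in $B(y,s)$ and equal to one on $B(y,s/2)$. Solve $\bar\partial u=f\bar\partial\chi$ with weight $\varphi_U+\ell\log|G|^2$. The function $\tilde f=\chi f-u$ is holomorphic and moderate on $B(y,s^+)$. On $B(y,\tau^{K+3}s)$ it satisfies $|f-\tilde f|\le t^{-k'}\tau^\ell$, where $k'$ is independent of $\ell$. Choosing a large standard $\ell$ makes the error smaller than any prescribed power of $t$.

After a standard number of steps we reach $s=r_1$. Repeat the argument once more on $U\setminus\{x\}$, with $G=F-F(y)$. By normality, the result extends to a holomorphic function on $U$ with moderate $L^2$ norm. By Cartan's theorem and the open mapping theorem, it extends to a fixed ambient neighbourhood of $x$ with moderate supremum. Since $|p|\le Ct$ on the annulus, a Taylor polynomial at $x$ gives the required approximation. ∎

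## 4 Derivations and vector fields

### 4.1 The velocity of a point

Let $\mathbb K$ be Robinson's field [Rob73] of moderate complex numbers modulo negligible ones. It is algebraically closed and has a valuation with value group $\mathbb R$, given by the standard part of $\log|a|/\log t$. It is spherically complete by saturation.

By [Kap42], it is isomorphic to a Hahn field $\Bbbk((t^{\mathbb R}))$ with $\mathbb C\subset\Bbbk$, compatibly with the elements $t^a$. Define
$$D\Big(\sum c_at^a\Big)=\sum a\,c_at^a .$$
This is a $\mathbb C$-linear derivation. Up to negligible errors,
$$|Da|\lesssim|a|,\qquad |a|\lesssim1\ \Longrightarrow\ Da\text{ is polynomially small}.\tag{4.1}$$
The second property holds because supports are well ordered.

Apply $D$ to the affine coordinates of a point $p$. The result is tangent to $X$ at $p$, so it defines a vector $Dp\in T_pX$ up to a negligible error. We call it the *velocity* of $p$. For a polynomial $P$ as in Proposition 3.3,
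$$D(P(p))=(DP)(p)+dP(Dp),\tag{4.2}$$
where $D$ acts on $P$ through its coefficients. In particular,
$$dF(Dp)=\mathsf EF(p)+A\,D(w(p)),\tag{4.3}$$
and the last term is polynomially small.

The map $p\mapsto Dp$ is not internal. Estimates involving it are meant pointwise, with constants that may depend on $p$. When such estimates combine to give an inequality between internal objects, overspill makes the constant uniform.

### 4.2 The Euler field

Write $\xi_{\mathcal C}$ for the $(1,0)$ part of $r\partial_r$ on $\mathcal C$.

**Lemma 4.1.** *There are a standard $b_0>0$ and an internal field $\Xi$ with limit $\xi_{\mathcal C}$ on the regular set, such that:*

1. *$|\Xi|\le C$, and $\bar\partial\Xi$ is polynomially small in $L^2$.*
2. *$|dF(\Xi)-\mathsf EF|\le t^{b_0}$ on $\{\varrho\ge t^{b_0}\}$.*
3. *$\|\nabla\Xi\|_{B(p,s)}\le Cs^{\gamma-1}$ if $s\ge t^{b_0}$ or $\varrho(p)\ge2t^{b_0}$.*

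*Proof.* Let $dF(\xi)$ be the orthogonal projection of $\mathsf EF$ to the image of $dF$, and put $\nu=\mathsf EF-dF(\xi)$. By (4.3) and overspill, $|\nu|\le t^\delta$ for a fixed standard $\delta>0$.

By Proposition 3.2(3), the first few derivatives of $\xi$ and $\nu$ are bounded by powers of $1/\varrho$. Also $dF(\bar\partial\xi)=-\bar\partial\nu$. By interpolation, $\bar\partial\xi$ and $\nabla\bar\partial\xi$ are bounded by $t^{\delta/4}\varrho^{-K'}$ for a standard $K'$.

We next bound $\xi$. Choose a standard $\kappa>0$ such that $\phi=(1+|\xi|^2)^\kappa\le C\varrho^{-1/2}$. For a holomorphic field on a Ricci-flat manifold, $\log(1+|\xi|^2)$ is subharmonic. The preceding bounds therefore give $\Delta\phi\ge-1$ on $\{\varrho\ge\sigma\}$, where $\sigma$ is a sufficiently small standard power of $t$.

Apply Green's formula on $B(p,r_0)$, with an additional cutoff across $\sigma\le\varrho\le4\sigma$. Using (2.1), we obtain for $\varrho(p)\geq10\sigma$
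$$\phi(p)\le C+C\int\phi+C\varrho(p)^{-2n}\sigma^{-2}\sigma^{-1/2}\sigma^3 .$$
The integral is finite by (2.1). Hence $|\xi|\le C$ where $\varrho\ge\sigma_1:=\sigma^{1/4n}$.

Cut off $\xi$ across $\sigma_1\le\varrho\le4\sigma_1$ to obtain $\Xi$. The cutoff contributes at most $C\sigma_1$ to $\int|\bar\partial\Xi|^2$. This proves (1), and (2) holds for small $b_0$. After decreasing $b_0$, we have $\|\bar\partial\Xi\|_B\le1$ on all balls occurring in (3). Now apply Lemma 2.5. ∎

### 4.3 Approximation of velocities

**Proposition 4.2.** *For each point $z$, there is an internal field $U_z$ on a ball of standard radius about $z$ such that*
$$|U_z|\lesssim1,\qquad|\bar\partial U_z|\lesssim1,\qquad|U_z(p)-Dp|\lesssim d(z,p)+\sigma_0 .$$

*Proof.* Fix a standard $\epsilon>0$, and put $\tau=t^\epsilon$ and $\lambda=\tau^{-4K-4}$.

**Step 1.** *On each ball $B(y,r)$ of non-negligible radius, there is an internal field $W$ with*
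$$|W(p)-Dp|\le\lambda\tau r\quad\text{whenever }\varrho(p)\ge\tau^2r .\tag{4.4}$$

If $r\ge\tau^2$, take $W=0$ and use (4.3) and Proposition 3.2(3).

Otherwise, approximate a chart of $B(y,r/\tau)$ on $B(y,2r)$ by a polynomial map $P$, to a sufficiently high power of $t$. At the points in question, $|v|\le Cr\tau^{-3K}|dP(v)|$. Since $|P|\le C$, equations (4.1) and (4.2) give
$$|dP(Dp)+(DP)(p)|\lesssim1 .$$
The polynomial $DP$ has a standard number of coefficients, so it has an internal representative. Let $W(p)$ minimize $|dP(W(p))+(DP)(p)|$. Then (4.4) follows; only the values of $W$ at these points will be used.

If $r\le\tau^2\sigma_0$, we can use holomorphic coordinates as the chart. Then $W$ is holomorphic and moderate, and (4.4) holds on the whole ball.

**Step 2.** Let $s_j=s_0\tau^j$, where $s_0$ is small and standard. Choose a standard $J$ with $s_J\le\tau^2\sigma_0$. *Every ball of radius $s_j$, $j\le J$, carries a moderate internal field $V$ with*
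$$|\bar\partial V|\le C\lambda,\qquad|V(p)-Dp|\le C\lambda s_{j+1}.\tag{4.5}$$

We use descending induction, starting from Step 1 at $j=J$. Given $B(y,s_j)$, take $W$ from Step 1 on the ball of twice the radius. For each $y'\in B(y,s_j)$, the induction hypothesis provides a moderate field $V'$ on $B(y',s_{j+1})$ with
$$|\bar\partial V'|\le C\lambda,\qquad|V'-W|\le C\lambda s_{j+1}\ \text{ on }\{\varrho\ge2\tau s_{j+1}\}.\tag{4.6}$$

These conditions are internal. By overspill we can therefore make an internal choice $V_{y'}$ satisfying (4.6), with uniform constants and a uniform moderate bound.

Apply Lemma 2.4 to $V_{y'}-V'$, using (2.1). It shows that $|V_{y'}(p)-Dp|\le C\lambda s_{j+1}$ on the ball of half the radius. In particular, neighbouring fields differ by at most $C\lambda s_{j+1}$. A partition of unity at scale $s_{j+1}$ now gives (4.5).

For $j=0$ we have $W=0$. Lemma 2.4 then also gives $|Dp|\le C\lambda$ everywhere.

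**Step 3.** Take the fields (4.5) on the balls $B(z,s_j)$, and join consecutive ones by cutoffs at radius $s_j$. The resulting field $U$ satisfies
$$|U|+|\bar\partial U|\le C\lambda,\qquad |U(p)-Dp|\le C\lambda\,(d(z,p)+\sigma_0).$$

Since $\epsilon$ was arbitrary, for each standard $k$ we obtain such a field $U^{(k)}$ with $t^{-1/k}$ in place of $C\lambda$. Consider the countably many internal conditions
$$|U|+|\bar\partial U|\le t^{-1/k},\qquad|U-U^{(k)}|\le2t^{-1/k}\big(d(z,\cdot)+\sigma_0\big).$$
Any finite set of them is satisfied by $U^{(k')}$ for large $k'$. Saturation gives $U_z$. ∎

Apply Lemma 2.5 with an exponent larger than $\gamma$. We obtain
$$T_s(U_z,p)\le1\quad\text{for polynomially small $s$ and $p$ near $z$}.\tag{4.7}$$

### 4.4 Matching with the Euler field

**Proposition 4.3.** *For each $z$ there is an internal field $V_z$ on the annulus with the following properties. The constants may depend on the points.*

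1. *$T(V_z,z)$ is finite.*
2. *$\|V_z-\Xi\|_{B(z,s)}\le Cs^\gamma$ if $s$ is not polynomially small.*
3. *$\|V_z-V_{z'}\|_{B(z,d)}\le Cd^\gamma$ if $d=d(z,z')\ge\sigma_0$.*

*Proof.* Choose a standard $0<b<b_0$ with $|D(w(z))|\le t^b$. By (2.1), there is a point $p\in B(z,t^b)$ with $\varrho(p)\ge ct^b$. Since $|w(p)-w(z)|\lesssim t^b$, we have $|D(w(p))|\lesssim t^b$.

Put $e=U_z-\Xi$. Equation (4.3), Lemma 4.1 and Proposition 4.2 give $|dF(e(p))|\lesssim t^b$. Moreover, $T_s(e,p)\le C$ for polynomially small $s$.

Let $r=t^{b/(K+2)}$. We claim that $|e(p)|\le Cr^\gamma$. Otherwise Lemma 2.6 applies to $e/|e(p)|$. It gives a holomorphic function $\zeta$ on $B(p,10r)$ with $|d\zeta|\le2$ and $|d\zeta(e(p))|\ge|e(p)|/2$. Proposition 3.2(2) then yields $|e(p)|\lesssim r^{-K}t^b=r^2$, a contradiction.

By (2.2), it follows that $\|e\|_{B(z,s)}\le Cs^\gamma$ for all polynomially small $s\ge r$. Put $V_z=\Xi+\chi e$, where $\chi$ equals one on $B(z,r)$ and is supported in $B(z,2r)$. Properties (1) and (2) follow from (4.7) and Lemma 4.1(3). We also have $\|V_z-U_z\|_{B(z,s)}\le Cs^\gamma$ for all polynomially small $s$.

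If $d$ is polynomially small, (3) follows from $|U_z-U_{z'}|\lesssim d$ on $B(z,d)$. Otherwise it follows from (2). ∎

## 5 A finiteness principle

The family $(V_z)$ is not internal. In this section we replace it by a single internal field.

**Theorem 5.1.** *There is an internal field $V$ on the annulus such that*
$$|\nabla^jV|\le C_j\,\varrho^{\gamma-j}\qquad(j\ge1\text{ standard}).$$
*It converges smoothly to $\xi_{\mathcal C}$ on the regular set. At every point, $|V|\approx|\xi_{\mathcal C}|$ and $dF(V)\approx\mathsf EF$.*

The proof adapts the iterated refinements and stopping argument used for Lipschitz selections [FS18].

### 5.1 Coherent families

Let $S$ be a maximal $\sigma_0$-separated subset of the annulus. Throughout this section, we compare only points whose distance is at most a small standard fraction of $r_0$.

Consider pairs $(W,p)$ with $p\in S$ and $T(W,p)\le C$. Two pairs $(W,p)$ and $(W',q)$ are *close at scale $s$* if
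$$d(p,q)\le s\quad\text{and}\quad\|W-W'\|_{B(p,s)}\le Cs^\gamma.$$
By (2.2) and volume doubling, closeness is symmetric and transitive and persists at larger scales, up to changing $C$. For $p=q$, it is equivalent to $|W(p)-W'(p)|\le Cs^\gamma$.

An internal family $(W_p)$ is *coherent* if any two members are close at scale $d(p,q)$, with uniform constants.

**Lemma 5.2.** *Let $\rho\ge0$ be a 1-Lipschitz function on $S'\subset S$, bounded by the allowed radius. Let $(W_p)$ be an internal family on $S'$ such that $W_p$ and $W_q$ are close at scale $d(p,q)+\rho(p)$. Suppose that each $S'\cap B(p,\rho(p))$ with $\rho(p)>0$ carries a coherent family close to $W_p$ at scale $\rho(p)$, with uniform constants. Then $S'$ carries a coherent family $(\tilde W_p)$ with $\tilde W_p$ close to $W_p$ at scale $\rho(p)$.*

*Proof.* Where $\rho=0$, keep $W_p$. On the rest of $S'$, take a Whitney partition of unity $\chi_i$ subordinate to balls $B(p_i,\rho(p_i)/10)$. It has bounded overlap and Lipschitz constants at most $C/\rho(p_i)$. Let $(W^i_p)$ be the corresponding local families, and put $\tilde W_p=\sum\chi_i(p)W_p^i$.

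If $d=d(p,q)\ge\rho(p)/10$, closeness follows by transitivity. Otherwise write
$$\tilde W_p-\tilde W_q=\sum\chi_i(q)(W^i_p-W^i_q)+\sum\big(\chi_i(p)-\chi_i(q)\big)(W^i_p-W_p).$$
On $B(p,d)$, the two sums have norms at most $Cd^\gamma$ and $C(d/\rho(p))\rho(p)^\gamma\le Cd^\gamma$. ∎

### 5.2 Refinements

Define an increasing sequence of internal seminorms by $N_0(W,p)=T(W,p)$ and
$$N_{\ell+1}(W,p)=T(W,p)+\sup_{q\ne p}\ \inf_{W'}\Big(N_\ell(W',q)+d(p,q)^{-\gamma}\|W-W'\|_{B(p,d(p,q))}\Big).$$
Proposition 4.3, induction and overspill show that
$$N_\ell(V_z,z)\ \text{ is finite for all $z\in S$ and all standard $\ell$}.\tag{5.1}$$

For $v\in T_pX$, put $|v|_\ell=\inf\{N_\ell(W,p):W(p)=v\}$. Let $\mu_{k,\ell}(p)$ be the minimum, over complex $k$-dimensional subspaces, of the maximum of $|v|_\ell$ on unit vectors. Set $\mu_{0,\ell}=0$ and $\mu_{n+1,\ell}=\infty$.

**Proposition 5.3.** *For each $0\le k\le n+1$, there are standard $\ell$ and $\eta>0$ with the following property. Suppose that*
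$$0<r\le\eta,\qquad r^\gamma\mu_{k,\ell}(y)\le\eta,\qquad N_\ell(V,y)\le1.$$
*Then $S\cap B(y,r)$ carries a coherent family close to $(V,y)$ at scale $r$, with constants independent of $V,y,r$.*

*Proof.* We use descending induction on $k$. The case $k=n+1$ is vacuous. Let $\ell',\eta'$ work for $k+1$, and put $\ell=\ell'+2$. We choose $\eta$ below.

**Step 1: normalization.** Take fields $e_1,\dots,e_k$, orthonormal at $y$, with $N_\ell(e_a,y)\le2\eta r^{-\gamma}$. Let $\zeta_b$ be the functions of Lemma 2.6, for a small $\delta$. Let $h_b$ be the harmonic replacement of $V\zeta_b$ on $B(y,10r)$, so that $\|V\zeta_b-h_b\|_{B(y,10r)}\le Cr^\gamma$.

For $p\in S\cap B(y,r)$, the definition of $N_\ell$ provides fields $V^p$ and $e^p_a$ with
$$N_{\ell'+1}(V^p,p)\le C,\qquad N_{\ell'+1}(e_a^p,p)\le C\eta r^{-\gamma},$$
$$\|V^p-V\|_{B(y,10r)}\le Cr^\gamma,\qquad\|e_a^p-e_a\|_{B(y,10r)}\le C\eta .$$
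By Lemma 2.5 and (2.2), the matrix $(e_a^p\zeta_b(p))$ is within $C(\delta+\eta)$ of the identity. Likewise, $|V^p\zeta_b(p)-h_b(p)|\le Cr^\gamma$.

Hence there are coefficients $|c_a|\le Cr^\gamma$ such that $W_p=V^p+\sum c_ae^p_a$ satisfies $W_p\zeta_b(p)=h_b(p)$ for all $b$. Then $N_{\ell'+1}(W_p,p)\le C$. Another application of Lemma 2.5 gives
$$\|W_p\zeta_b-h_b\|_{B(p,s)}\le Cs^\gamma\qquad(s\le4r).\tag{5.2}$$

**Step 2: comparison.** Let $d=d(p,q)$. Choose $W'$ with $N_{\ell'}(W',p)\le C$ such that $(W',p)$ is close to $(W_q,q)$ at scale $d$. Put $v=W'(p)-W_p(p)$. Then $|v|\le Cr^\gamma$ and $|v|_{\ell'}\le C$. By (5.2) at $p$ and at $q$, together with Lemma 2.5, we also have $|d\zeta_b(v)|\le Cd^\gamma$.

Subtract from $v$ a combination of the $e_a^p(p)$, with coefficients $O(d^\gamma)$, to get a vector $v'$ annihilated by all $d\zeta_b$. We still have $|v'|_{\ell'}\le C$. If $v'\neq0$, then $v'/|v'|$ and the $e_a^p(p)$ are uniformly linearly independent. Therefore
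$$\mu_{k+1,\ell'}(p)\le C\big(|v'|^{-1}+\eta r^{-\gamma}\big),\tag{5.3}$$
where $C$ is independent of the small number $\eta$.

Put $\rho_0(p)=\min\{r,(\eta'/\mu_{k+1,\ell'}(p))^{1/\gamma}\}$, and choose $\eta$ with $C\eta\le\eta'/2$. Then $|v'|\le C\rho_0(p)^\gamma$. This follows from (5.3) if $\rho_0(p)<r$, and from $|v'|\le Cr^\gamma$ otherwise. Thus $W_p$ and $W_q$ are close at scale $d+\rho_0(p)$.

**Step 3: patching.** Put $\rho(p)=\min_q(\rho_0(q)+d(p,q))$. This function is 1-Lipschitz and at most $\rho_0$. By transitivity, $W_p$ and $W_q$ are close at scale $d(p,q)+\rho(p)$. When $\rho(p)>0$, the induction hypothesis applies to a fixed multiple of $W_p$ on $B(p,\rho(p))$. Lemma 5.2 finishes the proof. ∎

*Proof of Theorem 5.1.* Let $r=1/|\log t|$, and take $\ell$ from Proposition 5.3 for $k=0$. By (5.1), Proposition 4.3(2) and overspill, we can choose fields $V'_y$ internally with
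$$N_\ell(V'_y,y)\le C,\qquad\|V'_y-\Xi\|_{B(y,r)}\le Cr^\gamma.$$
Apply Proposition 5.3, and then Lemma 5.2 with $\rho\equiv r$, using Lemma 4.1(3). We obtain a coherent family $(W_p)$ on $S$ with $\|W_p-\Xi\|_{B(p,r)}\le Cr^\gamma$.

Take a Whitney cover by balls $B_i$ of radius $c\varrho(p_i)$, with $p_i\in S$. Let $H_i$ be the harmonic replacement on $B_i$ of $W_{p_i}$ if $\varrho(p_i)<r$, and of $\Xi$ otherwise. Then $\|\nabla H_i\|_{B_i}\le C\varrho^{\gamma-1}$, and neighbouring $H_i$ differ by $O(\varrho^\gamma)$ in normalized $L^2$.

Ricci-flatness gives $\nabla^*\nabla(\nabla H_i)=\mathrm{Rm}*\nabla H_i$. Interior estimates and a smooth partition of unity therefore produce a bounded field $V$ with the required derivative bounds. Where $\varrho$ is not infinitesimal, $H_i\approx\Xi$ by Lemma 4.1(1). So $V$ converges to $\xi_{\mathcal C}$ on the regular set.

Finally, (2.1) gives $T(V,p)\le C$ at all points. By (2.2) and Lemma 2.5, the functions $|V|$ and $dF(V)$ are uniformly Hölder continuous. Their limits are thus determined by their values on the regular set. ∎

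# Part II. Curvature of the link

## 6 The quotient metric

Put $L=\{p\in U:|F(p)|=1\}$.

**Lemma 6.1.** *The set $L$ is diffeomorphic to the link and lies in the annulus, if $R$ was chosen large enough.*

*Proof.* Consider $H_s=(1-s)|F|^2+s|w|^2$ for $0\le s\le1$. On $\{H_s=1\}$ we have $|w|\lesssim1$, and the distance to $x$ is not negligible. So $Dp$ is defined there, and $dw(Dp)-\mathsf Ew(p)$ is polynomially small. Since $A$ commutes with $\mathsf E$, the derivative of $H_s$ along $Dp$ is at least $c$. The compact manifolds $\{H_s=1\}$ are therefore isotopic.

The last of them is a small level set of the function $\tau$ defined by $\sum\tau^{-2d_j}|z_j|^2=1$. Both $\tau$ and $|p|^2$ are definable in the o-minimal structure $\mathbb R_{\exp}$. By curve selection, no convex combination of their differentials vanishes near $x$, away from $x$. Hence some vector field increases both functions, and its flow identifies their small level sets, as in [Dur83].

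The link is connected. The part of $L$ in the annulus is non-empty, open and closed, so it is all of $L$. ∎

Let $Y=V+\bar V$. By Theorem 5.1, $Y|F|^2\ge c$ near $L$, so $Y$ is uniformly transverse to $L$. Also $|\nabla^jF|\le C_j\varrho^{1-j}$, so $L$ has bounded geometry at scale $\varrho$. Put $\hat g=|Y|^{-2}g$, and define a metric on $L$ by
$$h(u,u)=\hat g(u,u)-\hat g(u,Y)^2 .$$

**Lemma 6.2.** *On the regular set, $h$ converges smoothly to the metric of the cross-section of $\mathcal C$, which has $\operatorname{Ric}=m-1$. Everywhere on $L$,*
$$|\operatorname{Ric}(h)|\le C\varrho^{\gamma-2}.$$

*Proof.* The first assertion holds because $Y$ converges to $r\partial_r$, and $\{|F|=1\}$ meets each ray of $\mathcal C$ once.

For the second, rescale around a point so that its curvature radius is one, and rescale $Y$ to have length one. The derivatives of $Y$, and $\operatorname{Ric}(\hat g)$, are then $O(\varrho^\gamma)$.

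Let $\bar g$ be the $Y$-invariant metric agreeing with $\hat g$ along $L$. It differs from $\hat g$ by $O(\varrho^\gamma)$ in $C^3$, and its quotient by $Y$ is $h$. O'Neill's formula gives $\operatorname{Ric}(h)=O(\varrho^\gamma)$ in these units. Scaling back proves the lemma. ∎

**Lemma 6.3.** *Let $y\in L$ and let $r$ be infinitesimal. The blow-up at $(y,r)$ splits as $\mathbb R\times Z'$. The limit of $L$ is a uniformly Lipschitz graph over $Z'$. Over the regular set, $r^{-2}h$ converges smoothly to a constant multiple of the metric of $Z'$.*

*Proof.* The rescaled field $Y$ converges to a non-zero parallel field on the regular set. By Lemma 2.6, on each bounded ball it is the gradient of a harmonic function. This gives the splitting.

The functions $(|F|^2-1)/r$ converge to a Lipschitz function with constant positive derivative along $\mathbb R$. Its zero set is the limit of $L$. The last assertion follows from the definition of $h$. ∎

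We identify the limit of $L$ with $Z'$. By Lemma 6.3 and (2.1), there are standard $c_0,\kappa>0$ with the following property. The graph over $B_{Z'}(y,c_0)$ lies within distance $1/4$ of $y$, and it contains a point of curvature radius at least $2\kappa$. Its regular part is connected [CC00].

## 7 Conformal correction

### 7.1 A uniform weak Harnack inequality

On $(L,h)$, consider the subadditive and uniformly elliptic operator
$$\mathcal Pu=\Delta u+(m-2)\lambda_{\max}(\nabla^2u).$$
Call a $C^2$ function $v$ a *supersolution* if $\mathcal P(-v)\ge-\varrho^{\gamma_0-2}$. Balls are still those of $g$. Put
$$R(y,r)=\{z\in L:d(y,z)\le r/2,\ \varrho(z)\ge\kappa r\}.$$
Let $H(y,r)$ be the least constant such that
$$\min_{R(y,r)}v\le H(y,r)\big(v(y)+r^{\gamma_0}\big)$$
for all supersolutions $v\ge0$ on $L\cap\bar B(y,r)$. This definition is scale invariant, and $H(y,r)\le1$ if $\kappa r\le\varrho(y)$.

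**Proposition 7.1.** *There are standard $C$ and $r_2>0$ such that $H(y,r)\le C$ for all $y\in L$ and $r\le r_2$.*

*Proof.* Call $(y,r)$ *bad* if $r$ is infinitesimal and $H(y,r)$ is infinite. By overspill, it suffices to exclude bad pairs.

In the blow-up at $(y,r)$, call a point *bad* if it is the limit of the centre of a bad pair $(z,s)$ with $s/r\approx0$. Regular points are not bad. Near a point that is not bad, $H$ is uniformly bounded at all sufficiently small relative radii, by overspill.

**Step 1: the centre of a bad pair is a bad point.** Rescale so that $r=1$. Take an infinite $M<H(y,r)$ and a supersolution $v\ge0$ with
$$\Lambda:=\min_{R(y,1)}v>Ma,\qquad a:=v(y)+1 .$$
Let $\bar v$ be the lower semicontinuous limit of $v/\Lambda$. Then $\bar v(y)=0$, and $\mathcal P(-\bar v)\ge0$ in the viscosity sense on the regular set.

By the strong minimum principle, $\bar v>0$ on the regular part of $B_{Z'}(y,c_0)$. If $\bar v$ vanished at a point of this ball that is not bad, the local bound on $H$ would give a regular zero nearby. So $\bar v>0$ at all such points, and $y$ is bad.

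**Step 2: choice of a bad pair.** Let $\theta^*$ be the supremum of the standard parts of $r^{-2n}\operatorname{vol}B(y,r)$ over bad pairs. It is attained, by saturation.

Starting from a pair that attains it, Step 1 gives a bad pair $(y_1,s_1)$ that is infinitesimally smaller and infinitesimally near. Fix an infinite $M<H(y_1,s_1)$. Whenever possible, replace the current pair $(y,r)$ by one with $H>M$, radius at most $r/2$, and centre within $r$ of $y$. This internal process terminates, since $H\le1$ at tiny radii.

By volume monotonicity, the final pair $(y,r)$ still attains $\theta^*$. Rescale it to $r=1$. We then have
$$H(y,1)>M,\qquad H(z,s)\le M\quad\text{for }d(y,z)\le1,\ s\le\tfrac12 .\tag{7.1}$$

Every bad point of the blow-up has density at most $\theta^*$. This includes $y$, so the blow-up is a metric cone near $y$. By cone splitting, points off its maximal Euclidean factor have density greater than $\theta^*$, so they are not bad.

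Thus, near $y$, we have $Z'=\mathbb R^k\times C'$, and all bad points lie on the spine $\mathbb R^k\times\{o\}$. The cone $C'$ is singular, so $\dim C'\ge4$. Write $\mathsf x$ for the Euclidean coordinate and $\rho$ for the distance to the spine. Choose $v,a,\Lambda$ as in Step 1, for this $M$.

**Step 3: we have $\bar v\ge c\rho^\beta$ near $y$.** On the regular set,
$$\mathcal P(-\rho^\beta)=\beta\rho^{\beta-2}\big((m-1)(1-\beta)-(\dim C'-1)\big)\le-2\beta\rho^{\beta-2},$$
up to a constant positive factor from the normalization of the metric.

Fix a small $c_1$. For $|\mathsf x_0|\le c_1$, consider
$$\phi=\rho^\beta-|\mathsf x-\mathsf x_0|^2\quad\text{on}\quad\{\rho\le\delta,\ |\mathsf x-\mathsf x_0|\le c_1\}.$$
For small $\delta$, we have $\mathcal P(-\phi)<0$ on the regular set, and $\phi\le0$ on the spine and the lateral boundary. Step 1 gives $\bar v\ge c\phi$ on $\{\rho=\delta\}$, with $c$ independent of $\mathsf x_0$.

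Suppose that $\bar v-c\phi$ has a negative minimum, at a point $z$. Then $z$ is interior and off the spine. The viscosity inequality excludes regular $z$.

If $z$ is singular, we approximate $\phi$ near $z$ by an internal function $\tilde\phi$. On $\{\varrho\ge\sigma\}$, transplant $\phi$ using smooth convergence. On the rest, use the Whitney regularization at scale $\varrho$ of a Lipschitz extension. This is possible for every standard $\sigma>0$, hence for an infinitesimal $\sigma$.

We get $\tilde\phi\approx\phi$, with $\mathcal P(-\tilde\phi)<0$ where $\varrho\ge2\sigma$ and $|\nabla^2\tilde\phi|\le C/\varrho$ elsewhere. Since $\gamma_0<1$, subadditivity gives
$$\mathcal P\big(-(v/\Lambda-c\tilde\phi)\big)\ge-\epsilon\varrho^{\gamma_0-2},\qquad\epsilon\approx0 .$$
Subtract the minimum of $v/\Lambda-c\tilde\phi$, divide by $\epsilon$, and apply the local bound on $H$ near $z$. It follows that $\bar v-c\phi$ also attains its minimum at a regular point, a contradiction.

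Hence $\bar v\ge c\phi$. Varying $\mathsf x_0$ proves the claim.

**Step 4: descent.** Let $s$ be small and standard. Suppose that $z$ lies within a fixed distance $c_2$ of $y$ and that $v(z)\le a$. Put $b=\min_{L\cap\bar B(z,s)}v$.

Points of $R(z,s)$ have $\rho\ge cs$ in the limit, because the spine is singular. Apply (7.1) to $v-b$ and use Step 3. This gives
$$cMas^\beta-a\le M\big(v(z)-b+s^{\gamma_0}\big).$$
Since $a\ge1$, $\gamma_0>\beta$ and $M$ is infinite, we obtain $b\le v(z)-c'as^\beta$.

Starting at $y$, repeatedly move to the minimum point. We can make at least $c_2/2s$ moves. The total decrease of $v$ is at least $c''as^{\beta-1}$, which exceeds $a$ for small $s$. This contradicts $v\ge0$. ∎

### 7.2 Positivity of the Ricci curvature

*Proof of Theorems 1.1 and 1.2.* Fix a standard $\epsilon>0$. By Lemma 6.2 and overspill, there is an infinitesimal $\sigma$ such that $\operatorname{Ric}(h)\ge(m-1-\epsilon/2)h$ on $\{\varrho\ge\sigma\}$. Choose a smooth function $0\le f\le C\varrho^{\gamma-2}$, supported in $\{\varrho\le2\sigma\}$, with
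$$\operatorname{Ric}(h)\ge\Big(m-1-\frac\epsilon2-\frac f{2(m-2)}\Big)h .$$
Since $\gamma>\gamma_0$, we have $f\le\epsilon'\varrho^{\gamma_0-2}$ with $\epsilon'\approx0$.

The equation
$$\mathcal P\psi-\psi=-f$$
is a uniformly elliptic Bellman equation on a closed manifold. It has a $C^2$ solution, by Perron's method and the Evans–Krylov theorem [GT01, Chapter 17]. The maximum principle gives $\psi\ge0$.

We claim that $\psi\approx0$. Otherwise, put $v=1-\psi/\max\psi$. This function is non-negative, vanishes somewhere, and is an infinitesimal multiple of a supersolution. Proposition 7.1, at a standard radius, gives a point $z$ with $v(z)\approx0$ and $\varrho(z)\not\approx0$.

Near $z$ we have $f=0$, so $\mathcal P(-v)=1-v$. For a small standard $\delta$, the function $v+\delta\,d_h(z,\cdot)^2$ has a local minimum infinitesimally near $z$. At that point, $v\approx0$ and $\mathcal P(-v)\le C\delta$. This is a contradiction.

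Put $u=1+\psi$ and $h'=u^{2/(m-2)}h$. The conformal change formula gives
$$\operatorname{Ric}(h')=\operatorname{Ric}(h)-\frac{\nabla^2u}u-\frac{\Delta u}{(m-2)u}\,h+\frac{m-1}{m-2}\,\frac{du\otimes du}{u^2}\ \ge\ \operatorname{Ric}(h)+\frac{f-\psi}{(m-2)u}\,h .$$
Since $u\approx1$, we conclude that $\operatorname{Ric}(h')>(m-1-\epsilon)h'$. Smooth convergence on the regular set gives $\operatorname{vol}(h')>(\Theta-\epsilon)\operatorname{vol}(S^m)$.

These strict inequalities hold for almost every index $i$, and they persist when $u$ is approximated in $C^2$ by a smooth function. By Lemma 6.1, the resulting metric lives on the link. ∎
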